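\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\diff}{\mathrm d}
\newcommand{\bn}{\bar\nabla}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title{A universal bound for Einstein Dehn filling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Anderson and Bamler showed that a Dehn filling of a cusped hyperbolic $n$-manifold carries an Einstein metric once the slopes are longer than a threshold which depends on the volume. Bamler asked whether this dependence can be removed, as Hodgson and Kerckhoff did in dimension three. We prove that it can, for every $n\geq4$. In particular, the number of slopes to be excluded on each cusp is bounded in terms of $n$ alone. The proof uses a sum-of-squares argument at the endpoint of the Fredholm range for Poincar\'e--Einstein metrics, where it gives a sup-norm estimate which is independent of the volume.
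\end{abstract}

\section{Introduction}

Let $(M,g_0)$ be a connected, complete, non-compact hyperbolic $n$-manifold of finite volume, whose cusps have tori $T_1,\ldots,T_p$ as cross-sections. A \emph{slope} on the $j$th cusp is a primitive element $\sigma_j\in\pi_1(T_j)$. Given a slope on each cusp, the \emph{Dehn filling} $M_\sigma$ is the closed manifold obtained by replacing the $j$th cusp by $D^2\times T^{n-2}$, in such a way that $\sigma_j$ bounds the disc. The torus $T_j$ has a flat metric, well defined up to scale, and we set
\[
\ell(\sigma_j)=\frac{\text{length of a closed geodesic in the class }\sigma_j}{\text{length of a shortest closed geodesic of }T_j}.
\]

When $n=3$, Thurston \cite{Thurston} proved that $M_\sigma$ is hyperbolic provided finitely many slopes are avoided on each cusp. Hodgson and Kerckhoff \cite{HK} made this uniform. Their length threshold, and hence their bound on the number of excluded slopes, is the same for all $M$.

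When $n\geq4$ the natural conclusion is that $M_\sigma$ is Einstein. A gluing construction of such metrics was given by Anderson \cite{Anderson} and completed by Bamler \cite{Bamler}, who proved that there is a constant $L(n,V)$ such that $M_\sigma$ is Einstein whenever $\Vol(M)<V$ and every $\ell(\sigma_j)>L(n,V)$. (Bamler measures $\sigma_j$ on the boundary of the Margulis thin part. This differs from $\ell(\sigma_j)$ by a factor depending only on $n$.) In the introduction to \cite{Bamler} he asks whether $L$ can be chosen independently of the volume. Our main result answers this question.

\begin{theorem}\label{main}
For each $n\geq4$ there is a constant $L(n)$ with the following property. If $M$ is any finite-volume hyperbolic $n$-manifold with torus cusps and $\ell(\sigma_j)\geq L(n)$ for all $j$, then $M_\sigma$ carries a metric $g$ with $\Ric(g)=-(n-1)g$.
\end{theorem}

A lattice in $\R^{n-1}$ whose shortest non-zero vector has length $1$ has at most $(2L+1)^{n-1}$ vectors of length at most $L$. So we obtain the higher-dimensional form of the Hodgson--Kerckhoff bound.

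\begin{corollary}
After excluding at most $(2L(n)+1)^{n-1}$ slopes on each cusp, every Dehn filling of $M$ carries an Einstein metric.
\end{corollary}

To see where the difficulty lies, recall that on a Poincar\'e--Einstein $n$-manifold the gauge-fixed linearised Einstein operator is Fredholm for weights in $(0,n-1)$ \cite{Biquard,Lee}. Bounded tensors have weight $0$, which is just excluded, and the Green's function of $\Hy^n$ just fails to be integrable. So a pointwise small error need not be removable by a small correction. The existing perturbation results avoid this problem with a volume bound \cite{Anderson,Bamler} or with an error which is small in an integral sense. The second route is taken by Fine and Premoselli \cite{FP} and by Hamenst\"adt and J\"ackel \cite{HJ1,HJ2}, who build on unpublished work of Tian. In Theorem~\ref{main} there may be arbitrarily many cusps, with arbitrarily large cross-sections, and we assume only that the error is pointwise small.

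One step of the proof, in dimension four, draws on the approach to non-degeneracy of Fine \cite{Fine} and Fine, Krasnov and Singer \cite{FKS}. They express the linearised Einstein equation of a four-manifold through first-order operators on $\Lambda^+$-valued forms and separate off the gauge component. What remains integrates to a sum of squares as soon as $\Rm_+$, the self-dual block of the curvature operator, is negative. The four-dimensional filling model has $\Rm_+\leq0$, and this leads to a spectral gap in the one dimension where our scalar comparison argument gives none. For the main estimate, we run a sum-of-squares argument \emph{at the excluded weight} $0$, for the non-linear equation and in all dimensions. The outcome is that a small solution is nearly constant, in a suitable frame, most of the time along most geodesic rays. On the other hand, it cannot be nearly constant where a ray enters a cusp unless it nearly vanishes there. Almost every ray enters the cusps infinitely often, and this forces the estimate we need.

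\begin{remarks}
~\begin{enumerate}
\item Put $\ell=\min_j\ell(\sigma_j)$. The metric $g$ is within $C(n)\ell^{-(n-1)}$, in $C^{2,\alpha}$, of the explicit metric of \S\ref{approx}. Letting some of the slopes tend to infinity, one obtains complete Einstein metrics on the manifolds in which only the remaining cusps are filled.
\item Hodgson and Kerckhoff measure slopes on the torus of unit volume. That length is at most $C(n)\ell(\sigma_j)$, so Theorem~\ref{main} also holds with their normalisation. Unlike theirs, our constant is not explicit.
\item Playing a nearly constant boundary distortion against the deck group is an idea from quasiconformal rigidity, and in particular from McMullen's inflexibility theorem \cite{McMullen}. Proposition~\ref{critical} is a non-linear relative of the square function estimate for bounded harmonic functions \cite{FS}. The approximate solution, and the observation that constant deformations of a cusp need special treatment, are from \cite{Anderson,Bamler}.
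\end{enumerate}
\end{remarks}

In \S\ref{background} we collect what we need: \S\ref{gauge} recalls the gauge-fixed equation and its Weitzenb\"ock formulae, \S\ref{approx} describes the approximate solution and \S\ref{frames} sets up frames on hyperbolic space. Theorem~\ref{main} is proved in \S\ref{proof}.

\section{Background material}\label{background}

Throughout, $n\geq4$ and $N=n-1$. Positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $n$ and a fixed $\alpha\in(0,1)$, unless a subscript says otherwise. We fix a smooth non-decreasing function $\eta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\subsection{Gauge fixing and two Weitzenb\"ock formulae}\label{gauge}

For a metric $g$ and a small symmetric 2-tensor $h$, put $B_gh=\delta_gh+\frac12\diff\tr_gh$ and
\[
F_g(h)=2\left(\Ric(g+h)+N(g+h)+\delta^*_{g+h}B_gh\right).
\]
On a closed manifold, if $F_g(h)=0$ and $\Ric(g+h)<0$, then $\Ric(g+h)=-N(g+h)$; see \cite[Lemma~2.1]{Anderson} or \cite[\S2.2]{Bamler}. Write
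\[
L_g=\nabla^*\nabla-2\mathring R .
\]
The derivative of $F_g$ at $0$ is $L_g$ plus a zeroth order term which is linear in $\Ric(g)+Ng$. When $\Ric(g)=-Ng$, the operator $L_g$ preserves trace-free tensors and acts on multiples of $g$ as $\nabla^*\nabla+2N$. When $g$ is hyperbolic, $\mathring Rh=h-(\tr h)g$.

Suppose that $\Ric(g)=-Ng$ and that $h$ is trace-free with compact support. On an oriented four-manifold, $h$ can be regarded as an anti-self-dual 2-form with values in $\Lambda^+$. If $A$ is the Levi-Civita connection of $\Lambda^+$ then
\begin{equation}\label{chiral}
\tfrac12\langle L_gh,h\rangle_{L^2}=\|\diff_A^*h\|^2_{L^2}-\langle\Rm_+h,h\rangle_{L^2}.
\end{equation}
This is the counterpart for metrics of the identity for connections in \cite{Fine,FKS}. In this form it is due to Biquard and Rollin \cite[(4.6)]{BR}; see also \cite[\S1]{BO}. The sum of \eqref{chiral} over the two orientations is Koiso's formula \cite{Koiso}, which holds in all dimensions:
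\begin{equation}\label{koiso}
\langle L_gh,h\rangle_{L^2}=\|\diff^\nabla h\|_{L^2}^2+\|\delta h\|_{L^2}^2+\langle(N-\mathring R)h,h\rangle_{L^2}.
\end{equation}

\subsection{Black holes and the approximate solution}\label{approx}

The \emph{black hole} is $\R^2\times\R^{n-2}$ with the metric
\[
g_{\rm BH}=V^{-1}\diff\rho^2+V\diff\theta^2+\rho^2\diff x^2,\qquad V=\rho^2(1-\rho^{-N}).
\]
Here $\rho\geq1$ and $\theta\in\R/\frac{4\pi}N\mathbb Z$ are polar coordinates on $\R^2$, and $x\in\R^{n-2}$. The metric is smooth and complete, $\rho$ is a smooth function, and $\Ric=-Ng_{\rm BH}$. The curvature operator is diagonal on coordinate planes. With $z=\rho^{-N}\in(0,1]$, the sectional curvatures are
\begin{equation}\label{curvatures}
K_{\rho\theta}=-1+\tfrac12(n-2)(n-3)z,\quad K_{\rho x}=K_{\theta x}=-1-\tfrac12(n-3)z,\quad K_{xx'}=-1+z.
\end{equation}
See \cite[\S2.4]{Bamler}, where the radial coordinate is scaled differently.

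We cut each cusp of $M$ along the horospherical torus whose shortest closed geodesic has length $\mu$. By the Margulis lemma we can fix $\mu=\mu(n)\leq1$ so that these cusps lift to horoballs in $\Hy^n$ at mutual distance at least $1$. In each cusp choose coordinates in which
\[
g_0=\rho^{-2}\diff\rho^2+\rho^2(\diff\theta^2+\diff x^2)
\]
and $\sigma_j$ is translation by $4\pi/N$ in $\theta$. The cusp is then $\{\rho\leq e^S\}$, where $e^S=N\mu\,\ell(\sigma_j)/4\pi$. Note that $S$ varies from cusp to cusp. We call $s=S-\log\rho$ the \emph{depth}.

The group $\pi_1(T_j)/\langle\sigma_j\rangle$ acts freely and isometrically on the black hole, by translations in $(\theta,x)$. We form $M_\sigma$ by replacing the cusp with the quotient of the region $\{\rho\leq e^S\}$ of the black hole. For large $\ell$, define $\bar g$ to be $g_0+\eta(s)(g_{\rm BH}-g_0)$ on these pieces and $g_0$ elsewhere. Then:
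\begin{itemize}
\item $\bar g-g_0$ and its derivatives are $O(\rho^{-N})$ where $2\leq\rho\leq e^S$;
\item $F_{\bar g}(0)$ is supported in the \emph{gluing layers} $\{0\leq s\leq1\}$ and $\|F_{\bar g}(0)\|_{C^{0,\alpha}}\leq C\ell^{-N}$.
\end{itemize}
The curvature of $\bar g$ and each of its derivatives are uniformly bounded. H\"older norms are defined after pulling back by the exponential map to balls of a fixed small radius, so the Schauder estimates have uniform constants.

\subsection{Frames adapted to horospheres and spheres}\label{frames}

In the half-space model of $\Hy^n$, with height $y$, let $e_a=y\partial_a$ be the standard orthonormal frame, with $e_n=y\partial_y$. Indices $a,b,d$ run from $1$ to $n$ and the \emph{tangential} indices $i,j$ from $1$ to $N$. Repeated indices are summed. Let $\bn$ be the connection for which the $e_a$ are parallel. Then $\nabla=\bn+\Omega$, where $\Omega_n=0$, $\Omega_ie_j=\delta_{ij}e_n$ and $\Omega_ie_n=-e_i$. The only non-zero commutators are
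\begin{equation}\label{commutator}
\bn_n\bn_i-\bn_i\bn_n=\bn_i .
\end{equation}
On symmetric 2-tensors,
\begin{equation}\label{Omega}
\langle k,\Omega_ih\rangle=2(k_{na}h_{ia}-k_{ia}h_{na}).
\end{equation}
The operator $L=L_{g_0}$ is
\begin{equation}\label{L-frame}
L=-\bn_a\bn_a+N\bn_n-2\Omega_i\bn_i+\Lambda,\qquad \Lambda h=-\Omega_i\Omega_ih-2h+2(\tr h)g_0 .
\end{equation}
The endomorphism $\Lambda$ is symmetric. If $v$ is the $n$th row of the trace-free part of $h$, then \eqref{Omega} gives
\begin{equation}\label{mass}
\langle\Lambda h,h\rangle=2n|v|^2+\tfrac{2N}n(\tr h)^2 .
\end{equation}

\begin{definition}
We write $h^\circ$ for the trace-free part of the tangential block $(h_{ij})$, and set
\[
h^\perp=h-h^\circ,\qquad D(h)=|\bn h|+|h^\perp| .
\]
\end{definition}

So $\Lambda\geq0$, with kernel $\{h=h^\circ\}$. The tensors with $D(h)\equiv0$ are the constant trace-free changes of the flat metric on the horospheres.

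We will mostly use polar coordinates $(r,\omega)\in(0,\infty)\times S^N$ about a point $o\in\Hy^n$. Here we take $e_n=-\partial_r$ and define $\bn$ by $\nabla=\bn+(\coth r)\Omega$. This metric connection makes $e_n$ parallel. It is the Levi-Civita connection along each sphere and ordinary parallel transport along rays, and we use the latter to regard $h(r,\cdot)$ as a section of a fixed bundle over $S^N$. We define $h^\circ$, $h^\perp$ and $D(h)$ as before, and $\bn_a\bn_b$ means the second covariant derivative. For $r\geq1$, both $\coth r-1$ and the curvature of $\bn$ are $O(e^{-2r})$. So \eqref{commutator} and \eqref{L-frame} still hold, with errors $O(e^{-2r})$ in the coefficients.

Finally, we integrate against the measure
\[
\diff\lambda=\diff r\,\diff\omega=(\sinh r)^{-N}\diff\mathrm{vol}.
\]
This is the measure which corresponds to weight $0$. The divergence of a vector field $Y$ with respect to $\diff\lambda$ is exactly $\bn_aY_a$.

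\section{The proof of Theorem~\ref{main}}\label{proof}

We solve $F_{\bar g}(h)=0$ by the continuity method. The main step is the following a~priori estimate.

\begin{theorem}\label{apriori}
There are $\epsilon,\ell_0,C>0$, independent of $M$ and $\sigma$, with the following property. Suppose that $\ell\geq\ell_0$, that $\|h\|_{C^{2,\alpha}(M_\sigma)}\leq\epsilon$ and that $f=F_{\bar g}(h)-F_{\bar g}(0)$ is supported in the gluing layers. Then $\|h\|_{C^{2,\alpha}}\leq C\|f\|_{C^{0,\alpha}}$.
\end{theorem}

The argument is organised as follows.
\begin{itemize}
\item In \S\ref{models} we show that $\Hy^n$ and the black hole are non-degenerate, so that a bounded solution of the linearised equation vanishes if its boundary values do.
\item In \S\ref{weight0} we prove two weighted estimates for the non-linear equation on $\Hy^n$.
\item In \S\ref{counting} we build a weight which drops slightly each time a ray enters a cusp.
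\item In \S\ref{estimate} we use this weight to show that the limit of a sequence of counterexamples to Theorem~\ref{apriori} has zero boundary values.
\end{itemize}
Theorem~\ref{main} is then deduced in \S\ref{completing}.

\subsection{Non-degeneracy of the models}\label{models}

\begin{lemma}\label{gap}
Let $g$ be a hyperbolic metric, the black hole metric, or one of the quotients of the black hole from \S\ref{approx}. Then $\langle L_gh,h\rangle_{L^2}\geq c\|h\|^2_{H^1}$ for all compactly supported $h$. The same is true on $(M_\sigma,\bar g)$ once $\ell$ exceeds a constant depending only on $n$.
\end{lemma}

\begin{proof}
Since the curvature is bounded, it is enough to obtain $c\|h\|_{L^2}^2$ on the right. For the Einstein metrics we may also assume that $h$ is trace-free. In the hyperbolic case \eqref{koiso} gives the constant $n-2$.

On the black hole, the eigenvalues of $\mathring R$ on trace-free tensors are the negatives of the curvatures \eqref{curvatures}, together with $K_{\rho\theta}-2K_{\rho x}=1+\frac12n(n-3)z$. This last one is the largest. For $u=\rho^{-\beta}$ we compute
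\[
u^{-1}\nabla^*\nabla u=-u^{-1}\rho^{2-n}(\rho^{n-2}Vu')'=\beta(N-\beta)+\beta^2z .
\]
Any positive function $u$ satisfies $\int|\diff\varphi|^2\geq\int(u^{-1}\nabla^*\nabla u)\varphi^2$ for compactly supported $\varphi$. Taking $\varphi=|h|$ and using Kato's inequality,
\begin{equation}\label{hardy}
\langle L_gh,h\rangle_{L^2}\geq\int\left[\beta(N-\beta)-2+\left(\beta^2-n(n-3)\right)z\right]|h|^2 .
\end{equation}
If $n\geq5$, take $\beta=n-\frac74$. The bracket is $\frac34\beta-2>0$ at $z=0$ and $\frac14N$ at $z=1$, so it has a positive lower bound.

If $n=4$ no choice of $\beta$ works, and we turn to the chiral formula. By \eqref{curvatures}, the eigenvalues of $\Rm_+$ are $-1+z$, $-1-\frac z2$ and $-1-\frac z2$. So \eqref{chiral} gives $\langle L_gh,h\rangle_{L^2}\geq\int(2-2z)|h|^2$. With $\beta=3$, the bracket in \eqref{hardy} is $5z-2$. Combining the two inequalities with weights $\frac57$ and $\frac27$ gives the constant $\frac67$.

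On $M_\sigma$, choose $\varphi_1^2+\varphi_2^2=1$ with $\varphi_1=0$ where $s\geq S/2$, with $\varphi_2$ supported in $\{s>1\}$, and with $|\diff\varphi_1|+|\diff\varphi_2|\leq C/\log\ell$. On the support of $\varphi_2$ we have $\bar g=g_{\rm BH}$. On that of $\varphi_1$, the metric $\bar g$ is within $C\ell^{-N/2}$ of $g_0$ in $C^2$. The result now follows from
\[
\langle L_{\bar g}h,h\rangle_{L^2}=\sum_{j=1,2}\left(\langle L_{\bar g}(\varphi_jh),\varphi_jh\rangle_{L^2}-\int|\diff\varphi_j|^2|h|^2\right).\qedhere
\]
\end{proof}

\begin{lemma}\label{liouville}
Let $k$ be a bounded solution of $L_gk=0$. Suppose that either
\begin{enumerate}
\item $g$ is the metric of $\Hy^n$ and $k(r,\cdot)\to0$ weakly in $L^2(S^N)$ as $r\to\infty$; or
\item $g$ is the black hole metric and $k\to0$ uniformly as $\rho\to\infty$.
\end{enumerate}
Then $k=0$.
\end{lemma}

\begin{proof}
In the first case put $G=\mathrm{SO}(n)$ and $y=e^{-r}$. In the second put $G=S^1\times\R^{n-2}$ and $y=\rho^{-1}$. Let $\mathcal V$ be the space of tensors $\int_G\varphi(\gamma)\gamma^*k\,\diff\gamma$ with $\varphi\in C_c^\infty(G)$. It suffices to show that $\mathcal V=0$. The elements of $\mathcal V$ are bounded solutions which tend to zero uniformly as $y\to0$. (In the first case, this is because averaging against $\varphi$ is a smoothing operator on $S^N$.) Moreover $\mathcal V$ is preserved by Lie derivatives along the generators of $G$.

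Suppose that every element of $\mathcal V$ is $O(y^\nu)$, for some integer $0\leq\nu\leq N-2$. In this proof the constants may depend on the element. By the Schauder estimates, the covariant derivatives obey the same bound. Let $\kappa\in\mathcal V$. A unit tangential vector is a combination of generators of $G$ with coefficients $O(y)$, so $\bn_i\kappa$ and $\bn_i\bn_j\kappa$ are $O(y^{\nu+1})$. In both cases $L_g$ agrees with \eqref{L-frame} up to coefficients which are $O(y^2)$. So along each radial line, with $t=\log y$,
\[
-\ddot\kappa+N\dot\kappa+\Lambda\kappa=O(y^{\nu+1}).
\]
On each eigenspace of $\Lambda\geq0$, one characteristic exponent is at most $0$ and the other is at least $N$. Since $0<\nu+1<N$ and $\kappa\to0$, variation of constants gives $\kappa=O(y^{\nu+1})$, uniformly over the lines.

By induction $\kappa=O(y^{N-1})$, and $N-1>N/2$. Hence $\psi\kappa\in L^2$, where $\psi=1$ in the first case and $\psi=\exp(-\delta\sqrt{1+|x|^2})$ in the second, for any $\delta>0$. In both cases $|\diff\psi|\leq\delta\psi$. Applying Lemma~\ref{gap} to cut-offs of $\psi\kappa$ gives
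\[
c\|\psi\kappa\|_{L^2}^2\leq\int|\diff\psi|^2|\kappa|^2\leq\delta^2\|\psi\kappa\|^2_{L^2}.
\]
For small $\delta$ this forces $\kappa=0$.
\end{proof}

\subsection{The Einstein equation at the critical weight}\label{weight0}

In this subsection $h$ is a symmetric 2-tensor on $\Hy^n$ with $\|h\|_{C^2}\leq m$, where $m$ is smaller than a constant depending only on $n$. We put $E=F_{g_0}(h)$ and $D=D(h)$, in polar coordinates about any point.

The measure $\diff\lambda$ has infinite mass, so it is not enough to know that the non-linear terms are $O(m^2)$. We need the following finer description.

\begin{lemma}\label{structure}
On $\{r\geq1\}$ we have $Lh=\bn_aY_a+Z+Z'$, where
\[
|Y|+|Z'|\leq CmD,\qquad (Z')^\circ=0,\qquad |Z|\leq C\left(D^2+|E|+me^{-r}\right).
\]
\end{lemma}

\begin{proof}
We begin in the half-space. Let $\gamma=(\delta_{ij}+h_{ij})$ be the tangential block of $g_0+h$, and define
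\[
\Pi_hk=k-\frac{k_{ii}}{\tr\gamma}\,h^\circ .
\]
Then $\Pi_0$ is the identity, and $(\Pi_hk)^\circ=0$ whenever the tangential block of $k$ is a multiple of $\gamma$. The operator $F_{g_0}$ is quasilinear with linearisation $L$. Substituting $\nabla=\bn+\Omega$ gives
\begin{equation}\label{expansion}
\Pi_hF_{g_0}(h)-Lh=\mathcal A^{ab}(h)\bn_a\bn_bh+\mathcal B^a(h)\bn_ah+\mathcal C(h)+O(|\bn h|^2).
\end{equation}
The coefficients are universal smooth $\mathrm O(N)$-equivariant functions of the matrix $h$, with $\mathcal A,\mathcal B=O(|h|)$ and $\mathcal C=O(|h|^2)$. We claim that, for tangential trace-free matrices $u,u'$,
\begin{equation}\label{null}
\mathcal C(u)=0,\qquad \mathcal C(h)^\circ=O(|h^\perp|^2),\qquad(\mathcal B^a(u)u')^\circ=0 .
\end{equation}

To prove this, take $h$ to depend only on $t=\log y$, with $h_{in}=0$. So
\[
g_0+h=(1+h_{nn})\diff t^2+e^{-2t}\gamma_{ij}(t)\diff x^i\diff x^j .
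\]
The level sets have shape operator $W=(1+h_{nn})^{-1/2}(-1+\frac12\gamma^{-1}\dot\gamma)$. The tangential Ricci endomorphism is $-W'-(\tr W)W$, where the prime is the arc-length derivative. By linearity and $\mathrm O(N)$-equivariance, $B_{g_0}h=\xi\,\diff t$, where $\xi$ is linear in $h_{nn}$, $h_{ii}$ and their derivatives. It follows that, modulo multiples of $\gamma$ and terms quadratic in $\dot h$, the tangential block of $F_{g_0}(h)$ is
\begin{equation}\label{ode}
(1+h_{nn})^{-1}\left(-\ddot\gamma+N\dot\gamma+\xi\dot\gamma\right).
\end{equation}
We now read off \eqref{null}.
\begin{itemize}
\item If $h=u$ is constant, then $g_0+h$ is hyperbolic, $\xi=0$ and $Lu=0$. So $\mathcal C(u)=0$.
\item If $h$ is constant with $h_{in}=0$, then \eqref{ode} vanishes and $(\Lambda h)^\circ=0$, so $\mathcal C(h)^\circ=0$. The element $-1\in\mathrm O(N)$ changes the sign of $h_{in}$ and fixes the other components. So $\mathcal C(h)^\circ$ is even in $(h_{in})$, which gives the second statement.
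\item The same symmetry gives $(\mathcal B^i(u)u')^\circ=0$. If $h=u(t)$, then \eqref{ode} shows that $(\Pi_hF_{g_0}(h))^\circ=-\ddot u+N\dot u+O(|\dot u|^2)$, whilst $Lh=-\ddot u+N\dot u$. So $(\mathcal B^n(u)u')^\circ=0$.
\end{itemize}

In polar coordinates \eqref{expansion} holds with the same coefficients and an additional error $O(me^{-2r})$. Since $\bn$ is an $\mathrm O(N)$-connection, we can differentiate the coefficients by the chain rule. With $u=h^\circ$ we find
\begin{align*}
\mathcal A^{ab}(h)\bn_a\bn_bh&=\bn_a\left(\mathcal A^{ab}(h)\bn_bh\right)+O(D^2),\\
\mathcal B^a(h)\bn_ah&=\bn_a\left(\mathcal B^a(u)h^\perp\right)+\mathcal B^a(u)\bn_au+O(D^2).
\end{align*}
Put $Y_a=-\mathcal A^{ab}(h)\bn_bh-\mathcal B^a(u)h^\perp$ and $Z'=-\mathcal B^a(u)\bn_au-\mathcal C(h)^\perp$. The first statement in \eqref{null} gives $\mathcal C(h)=O(|h||h^\perp|)$, and hence the bound on $Z'$. The second gives the bound on the remainder $Z$, and the third gives $(Z')^\circ=0$.
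\end{proof}

The next result says that $D$ is square integrable and that averages of $h^\circ$ are almost conserved along rays.

\begin{proposition}\label{critical}
Let $w\geq0$ be a smooth function with compact support in $\{r\geq1\}$. Then
\begin{equation}\label{square}
\int wD^2\,\diff\lambda\leq Cm^2\int\left(|\diff w|+e^{-r}w\right)\diff\lambda+Cm\int w|E|\,\diff\lambda .
\end{equation}
Moreover, if $\phi=\phi^\circ$ is smooth on $\{r>0\}$ and parallel along rays, then
\begin{equation}\label{conservation}
\left|\int(\partial_rw)\langle h,\phi\rangle\,\diff\lambda\right|\leq C_\phi\int\left(|\diff w|D+w\left(D^2+|E|+me^{-r}\right)\right)\diff\lambda .
\end{equation}
\end{proposition}

\begin{proof}
Write $P\simeq Q$ if $P-Q=\bn_aU_a+O(m^2e^{-r})$ for a vector field $U=O(m^2)$. In this case $\int w(P-Q)\,\diff\lambda$ is bounded by the first term on the right of \eqref{square}.

We have $\nabla^*\nabla|h|^2\simeq(-\bn_a\bn_a+N\bn_n)|h|^2\simeq0$, and so
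\begin{equation}\label{form}
\langle Lh,h\rangle\simeq|\bn h|^2+2\langle\bn_ih,\Omega_ih\rangle+\langle\Lambda h,h\rangle .
\end{equation}
We claim that this is equivalent to a function which is at least $cD^2$. The trace and trace-free parts of $h$ decouple in \eqref{form}, and the trace contributes $\frac1n(|\diff\tr h|^2+2N(\tr h)^2)$. So to prove the claim we may assume that $\tr h=0$.

Put $v_a=h_{na}$ and $q_b=\bn_ah_{ab}$. Then
\[
h_{na}\bn_ih_{ia}=\langle v,q\rangle-\tfrac12\bn_n|v|^2\simeq\langle v,q\rangle,\qquad h_{ia}\bn_ih_{na}\simeq-\langle v,q\rangle .
\]
By \eqref{Omega} and \eqref{mass}, equation \eqref{form} becomes
\begin{equation}\label{form2}
\langle Lh,h\rangle\simeq|\bn h|^2-8\langle v,q\rangle+2n|v|^2 .
\end{equation}
As in \eqref{chiral} and \eqref{koiso}, we now replace the full derivative by an exterior derivative and a divergence. Let $T_{abd}=\bn_ah_{bd}-\bn_bh_{ad}$. Integrating by parts twice and using \eqref{commutator},
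\[
\bn_ah_{bd}\bn_bh_{ad}\simeq|q|^2-h_{id}\bn_ih_{nd}+h_{nd}\bn_ih_{id}\simeq|q|^2+2\langle v,q\rangle .
\]
Hence
\begin{equation}\label{hodge}
|\bn h|^2\simeq\tfrac12T_{abd}T_{abd}+|q|^2+2\langle v,q\rangle .
\end{equation}
Next we separate off the gauge component of $T$. As $h$ is trace-free, $q_b$ is the sum of the $N$ numbers $T_{aba}$ with $a\neq b$. By Cauchy--Schwarz, $\frac12T_{abd}T_{abd}\geq|q|^2/N$. Apply \eqref{hodge} to a fraction $1-\delta$ of the first term in \eqref{form2}. This shows that $\langle Lh,h\rangle$ is equivalent to a function bounded below by
\[
\delta|\bn h|^2+(1-\delta)\frac nN|q|^2-(6+2\delta)\langle v,q\rangle+2n|v|^2 .
\]
For $n\geq4$ we have $2n^2/N>9$. So for small $\delta>0$ the quadratic form in $(q,v)$ is positive definite. Since $|h^\perp|\leq C|v|$, the claim follows.

Now pair Lemma~\ref{structure} with $h$. We have $\langle\bn_aY_a,h\rangle\simeq-\langle Y_a,\bn_ah\rangle$ and $\langle Z',h\rangle=\langle Z',h^\perp\rangle$. So $\langle Lh,h\rangle$ is also equivalent to a function which is $O(mD^2+m|E|)$. Integrating against $w\,\diff\lambda$ and absorbing the term $mD^2$ proves \eqref{square}.

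For \eqref{conservation}, note that $(\Lambda h)^\circ=0$ and that $(\Omega_ih)^\circ$ involves only $h^\perp$, by \eqref{Omega}. Taking the tangential trace-free parts of \eqref{L-frame} and Lemma~\ref{structure} therefore gives
\[
N\bn_nh^\circ=\bn_aY'_a+O\left(D^2+|E|+me^{-r}\right),\qquad|Y'|\leq CD .
\]
Pair this with $w\phi$ and integrate by parts, using $\bn_n\phi=0$ and $|\bn_i\phi|\leq C_\phi e^{-r}$.
\end{proof}

\subsection{A weight which counts visits to the cusps}\label{counting}

Write $M=\Hy^n/\Gamma$ and fix $o\in\Hy^n$. From now on a \emph{horoball} means a lift of one of the cusps chosen in \S\ref{approx}. We use two facts, both visible in the half-space model with the horoball centred at infinity.
\begin{itemize}
\item If a horoball is at distance $d>0$ from $o$, the rays from $o$ which reach depth $s$ in it form a cone of half-angle $\arcsin e^{-d-s}$. If $o$ lies in the horoball at depth $s_0<s$, the half-angle is $\arcsin e^{s_0-s}$.
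\item A geodesic spends time at most $C$ in a layer $\{j\leq s\leq j+1\}$ of a horoball.
\end{itemize}

For each horoball at distance at least $10$ from $o$, let $p=(r_p,\omega_p)$ be its closest point to $o$. These points form a $1$-separated set $\mathcal P$. Put
\[
\psi_p(r,\omega)=\eta(r-r_p)\,\eta\!\left(2-2e^{r_p}\angle(\omega,\omega_p)\right).
\]
This function is non-decreasing in $r$. It is supported in the shadow
\[
\Sigma_p=\{r\geq r_p,\ \angle(\omega,\omega_p)\leq e^{-r_p}\}
\]
and satisfies $|\diff\psi_p|\leq Ce^{-(r-r_p)}$. Given $J\geq1$, define
\[
\chi=\exp\Big(-\frac1J\sum_{p\in\mathcal P}\psi_p\Big),\qquad a_p=\chi(p)e^{-Nr_p}.
\]

\begin{lemma}\label{weight}
The function $\chi$ has the following properties.
\begin{enumerate}
\item $\chi(o)=1$ and $|\diff\log\chi|\leq C/J$.
\item $\chi\leq C\chi(p)$ on $\Sigma_p$ and on the horoball containing $p$.
\item $\sum_pa_p\leq CJ$ and $\int|\diff\chi|\,\diff\lambda\leq C$.
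\item $\chi(r,\omega)\to0$ as $r\to\infty$, for almost every $\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(r,\omega)\in\Sigma_p$, then $p$ is within distance $1$ of $(r_p,\omega)$. As $\mathcal P$ is separated, boundedly many such $p$ have $r_p$ in a given unit interval. So $\sum_p|\diff\psi_p|$ is bounded by a geometric series, which proves (1).

If $(r,\omega)$ lies in $\Sigma_p$ or in the horoball containing $p$, then $r\geq r_p$ and $(r_p,\omega)$ is within distance $1$ of $p$. Since $\chi$ is non-increasing in $r$, (2) follows from (1).

By (1) again, $\int\chi\,\partial_r\psi_p\,\diff\lambda\geq ca_p$. Therefore
\[
c\sum_pa_p\leq J\int(-\partial_r\chi)\,\diff\lambda\leq J\Vol(S^N).
\]
By (2), $\int\chi|\diff\psi_p|\,\diff\lambda\leq Ca_p$. Summing over $p$ completes the proof of (3).

The geodesic flow of a finite-volume hyperbolic manifold is ergodic (Hopf's theorem; see \cite{Nicholls}). Whether a ray has dense image in $M$ depends only on its endpoint at infinity, so almost every ray from $o$ has dense image. Horoballs are convex, so such a ray reaches depth $2$ in infinitely many different horoballs. For each of the corresponding points $p$, the function $\psi_p$ is eventually $1$ along the ray. This proves (4).
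\end{proof}

The next lemma uses the fact that each cusp contains a parabolic which is much shorter than the slope.

\begin{lemma}\label{parabolic}
For each $R\geq2$ there are constants $C_R$ and $r_R\geq R+2$ such that, if $p\in\mathcal P$ has $r_p\geq r_R$ and $h$ is $\Gamma$-invariant, then
\[
\int_{B_R(p)}|h|^2\,\diff\mathrm{vol}\leq C_R\int_{B_R(p)}D(h)^2\,\diff\mathrm{vol}.
\]
\end{lemma}

\begin{proof}
There is a parabolic $\gamma\in\Gamma$ which translates the horosphere through $p$ by exactly $\mu$. We use only invariance under $\gamma$. Suppose the result is false, and take counterexamples with $r_p\to\infty$, $\|h\|_{L^2(B_R(p))}=1$ and $\|D(h)\|_{L^2(B_R(p))}\to0$. After applying isometries we may assume that $p$, the horoball and $\gamma$ are fixed. The points $o$ then recede along the outward normal geodesic at $p$. Take its endpoint as the point $\infty$ of a half-space model. It is not the fixed point of $\gamma$.

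On $B_R(p)$, the polar vector field $e_n$ and connection $\bn$ converge to those of the half-space. The tensors $h$ are bounded in $H^1$, so a subsequence converges in $L^2$ to a tensor $u\neq0$ with $D(u)=0$. This means that $u$ has constant components in the frame $e_a$ and that $u(e_n,\cdot)=0$.

Since $\gamma^*u=u$ near $p$, the tensor $u$ also annihilates $\gamma^*e_n$ there. This is the unit vector field pointing to the finite boundary point $\gamma^{-1}(\infty)$. Over any open set, its components in the frame $e_a$ span $\R^n$. So $u=0$, a contradiction.
\end{proof}

\subsection{The a priori estimate}\label{estimate}

Suppose that Theorem~\ref{apriori} is false. Then there is a sequence of manifolds $M$, slopes $\sigma$ and tensors $h\neq0$, with $f$ supported in the gluing layers, for which
\begin{equation}\label{sequence}
\ell\to\infty,\qquad m:=\|h\|_{C^{2,\alpha}}\to0,\qquad\|f\|_{C^{0,\alpha}}/m\to0 .
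\end{equation}
We omit the index of the sequence from the notation.

\begin{proposition}\label{away}
For each term of the sequence choose a point $o\in M_\sigma$. Suppose that either these points lie outside the filled cusps, or they lie inside them and $\rho(o)\to\infty$. Then $|h(o)|/m\to0$.
\end{proposition}

\begin{proof}
Multiply $h$ by $\eta(\rho-2)$ in each filled cusp. The result can be regarded as a tensor on $M$, and we lift it and $o$ to $\Hy^n$ without changing their names. Now $h$ is $\Gamma$-invariant and $\|h\|_{C^{2,\alpha}}\leq Cm$, so \S\ref{weight0} applies.

The expression $F_g(h)-F_g(0)$ is a smooth function of the 2-jets of $g$ and $h$ which vanishes with the 2-jet of $h$. Since $\bar g-g_0=O(\rho^{-N})$, the tensor $E=F_{g_0}(h)$ vanishes outside the horoballs, and in each horoball
\begin{equation}\label{error}
|E|\leq C\|f\|_{C^0}\mathbf 1_{\{s\leq1\}}+Cm\,e^{-N(S-s)}\mathbf 1_{\{s\leq S\}} .
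\end{equation}
In particular $E/m\to0$ on balls of fixed radius about $o$. So every subsequence has a further subsequence along which $h/m$ converges in $C^2_{\rm loc}$ to a bounded solution of $Lk=0$. We must show that $k=0$.

\medskip\noindent\emph{Step 1: the total error is small.} Consider the horoball containing $p\in\mathcal P$. By the two facts in \S\ref{counting} and Lemma~\ref{weight}(2), the integral of $\chi\,\diff\lambda$ over the layer $\{j\leq s\leq j+1\}$ is at most $Ca_pe^{-Nj}$. By \eqref{error}, this horoball contributes at most
\[
Ca_p\left(\|f\|_{C^0}+mSe^{-NS}\right)
\]
to $\int\chi|E|\,\diff\lambda$.

There are boundedly many horoballs within distance $10$ of $o$. For one of these, let $s_0$ be the depth of $o$ in it, with $s_0=0$ if $o$ is outside. The $j$th layer has $\lambda$-measure at most $C\min(1,e^{-N(j-s_0)})$. So the contribution of this horoball is at most
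\[
C\|f\|_{C^0}+Cm(1+S-s_0)e^{-N(S-s_0)},
\]
and $S-s_0\to\infty$ by hypothesis.

By Lemma~\ref{weight}(3), we conclude that $\int\chi|E|\,\diff\lambda\leq J\delta m$, for a positive sequence $\delta\to0$ which does not depend on $J$. We now choose $J=\delta^{-1/2}$. Then
\begin{equation}\label{small-error}
J\to\infty,\qquad\frac1m\int\chi|E|\,\diff\lambda\to0,
\end{equation}
and $\chi\to1$ locally uniformly, by Lemma~\ref{weight}(1).

\medskip\noindent\emph{Step 2: $D$ is square integrable.} For $R\geq1$ and $T>R+1$ put
\[
w_{R,T}=\chi\,\eta(r-R)\left(1-\eta(r-T)\right).
\]
By Lemma~\ref{weight}(3), $\int|\diff w_{R,T}|\,\diff\lambda\leq C$. Use $w_{1,T}$ in \eqref{square} and let $T\to\infty$. This gives the first inequality below, and the second follows by passing to the limit:
\begin{equation}\label{energy}
\int_{r\geq2}\chi D^2\,\diff\lambda\leq Cm^2,\qquad\int_{r\geq2}D(k)^2\,\diff\lambda\leq C .
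\end{equation}

\medskip\noindent\emph{Step 3: $h$ is small where the weight drops.} We claim that
\begin{equation}\label{I}
I:=\int|\diff\chi|\left(|h|+D\right)\diff\lambda\qquad\text{satisfies}\qquad I/m\to0 .
\end{equation}
By Lemma~\ref{weight}(2),
\[
I\leq\frac CJ\sum_p\chi(p)\int_{\Sigma_p}e^{-(r-r_p)}\left(|h|+D\right)\diff\lambda .
\]
Fix $R\geq2$. By Lemma~\ref{weight}(3), the regions $\Sigma_p\cap\{r\geq r_p+R-1\}$ contribute at most $Cme^{-R}$ in total. The rest of $\Sigma_p$ lies in $B_R(p)$. The points with $r_p<r_R$ number at most $C_R$, so they contribute at most $C_Rm/J$.

For each remaining point, $\chi\,\diff\lambda$ is comparable to $a_p\,\diff\mathrm{vol}$ on $B_R(p)$, and these balls have bounded overlap, with constants depending on $R$. By Lemma~\ref{parabolic} and Cauchy--Schwarz, they contribute at most
\[
\frac{C_R}J\sum_{r_p\geq r_R}a_p\Big(\int_{B_R(p)}D^2\,\diff\mathrm{vol}\Big)^{1/2}
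\leq\frac{C_R}J\Big(\sum_pa_p\Big)^{1/2}\Big(\int_{r\geq2}\chi D^2\,\diff\lambda\Big)^{1/2}
\leq\frac{C_Rm}{\sqrt J}.
\]
So $\limsup I/m\leq Ce^{-R}$ for every $R$, which proves \eqref{I}.

\medskip\noindent\emph{Step 4: the boundary values of $k$ vanish.} Use $w_{R,T}$ in \eqref{conservation}, with $R\geq2$. For a fixed term of the sequence, let $T\to\infty$. The terms which contain $\eta'(r-T)$ tend to zero, by Lemma~\ref{weight}(4) and dominated convergence. We are left with
\begin{multline*}
\left|\int\eta'(r-R)\chi\langle h,\phi\rangle\,\diff\lambda\right|\\
\leq C_\phi\left(\int_{R\leq r\leq R+1}D\,\diff\lambda+I+\int_{r\geq2}\chi\left(D^2+|E|\right)\diff\lambda+me^{-R}\right).
\end{multline*}
Divide by $m$ and pass to the limit along the sequence. By \eqref{small-error}, \eqref{energy} and \eqref{I},
\begin{equation}\label{limit}
\left|\int\eta'(r-R)\langle k,\phi\rangle\,\diff\lambda\right|\leq C_\phi\left(\int_{R\leq r\leq R+1}D(k)\,\diff\lambda+e^{-R}\right).
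\end{equation}
By \eqref{energy}, the integral of $D(k)^2$ over $\{R\leq r\leq R+1\}$ tends to zero as $R\to\infty$. Hence the right side of \eqref{limit} tends to zero. For the same reason $k^\perp(R,\cdot)\to0$ in $L^2(S^N)$, and so does $k(r,\cdot)-k(R,\cdot)$, uniformly for $r\in[R,R+1]$. It follows that $\int_{S^N}\langle k(R,\cdot),\phi\rangle\,\diff\omega\to0$ for every smooth $\phi=\phi^\circ$. As $k$ is bounded, $k(R,\cdot)\to0$ weakly in $L^2(S^N)$. Lemma~\ref{liouville} now gives $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{apriori}]
Take a sequence as in \eqref{sequence}. We have
\[
\|L_{\bar g}h\|_{C^{0,\alpha}}\leq\|f\|_{C^{0,\alpha}}+Cm(m+\ell^{-N}),
\]
so $L_{\bar g}h/m\to0$ in $C^{0,\alpha}$. By the Schauder estimate, there are points at which $|h|\geq cm$. By Proposition~\ref{away}, applied to subsequences, these points eventually lie in filled cusps and $\rho$ is bounded along them.

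Lift $h/m$ from these filled cusps to the black hole, and translate in $x$ so that the points stay in a compact set. As $\ell\to\infty$, the domains exhaust the black hole. A subsequence converges in $C^2_{\rm loc}$ to a bounded solution $k\neq0$ of $L_{g_{\rm BH}}k=0$.

This solution tends to zero uniformly as $\rho\to\infty$. If it did not, a diagonal subsequence would give points $o$ with $\rho(o)\to\infty$ and $|h(o)|/m$ bounded away from zero, contrary to Proposition~\ref{away}. So $k=0$ by Lemma~\ref{liouville}, which is a contradiction.
\end{proof}

\subsection{Completing the proof}\label{completing}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\|h\|_{C^{2,\alpha}}\leq\epsilon$. The derivative of $F_{\bar g}$ at $h$ differs from $L_{\bar g}$ by a second order operator whose leading coefficients are $O(\epsilon)$ in $C^1$ and whose other coefficients are $O(\epsilon+\ell^{-N})$ in $C^0$. We decrease $\epsilon$ and increase $\ell_0$, independently of $M$, so that by Lemma~\ref{gap} this derivative is strongly elliptic and coercive on $H^1(M_\sigma)$. It is then an isomorphism $C^{2,\alpha}\to C^{0,\alpha}$. We may also assume that $\Ric(\bar g+h)<0$ for all such $h$.

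For $t\in[0,1]$ consider the equation
\begin{equation}\label{path}
F_{\bar g}(h)=(1-t)F_{\bar g}(0).
\end{equation}
Here $f=-tF_{\bar g}(0)$ is supported in the gluing layers. By Theorem~\ref{apriori}, any solution with $\|h\|_{C^{2,\alpha}}\leq\epsilon$ satisfies $\|h\|_{C^{2,\alpha}}\leq C\ell^{-N}$. Choose $L(n)\geq\ell_0$ so that $CL(n)^{-N}\leq\epsilon/2$, and assume that $\ell\geq L(n)$.

Consider the set of $t$ for which \eqref{path} has a solution with $\|h\|_{C^{2,\alpha}}\leq\epsilon/2$. It contains $0$, and it is closed by the Arzel\`a--Ascoli theorem. It is open, because the implicit function theorem gives solutions of norm at most $\epsilon$ for nearby $t$, and we have just seen that these have norm at most $\epsilon/2$. So it contains $1$.

We thus have a solution of $F_{\bar g}(h)=0$ with $\|h\|_{C^{2,\alpha}}\leq C\ell^{-N}$, and it is smooth by elliptic regularity. The metric $g=\bar g+h$ has negative Ricci curvature, so $\Ric(g)=-(n-1)g$ by \S\ref{gauge}.
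\end{proof}

\end{document}
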